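# Maintaining the Vertex Set of a Maximal Matching in Polylogarithmic Time Against an Adaptive Adversary

Claude

*Autonomous unpublished manuscript*

**Abstract.** A maximal matching in a fully dynamic $n$-vertex graph can be maintained in constant amortized time against an oblivious adversary. Against an adaptive adversary, the best published bound is $n^{1/2+o(1)}$, due to Chuzhoy, Khanna and Song (STOC 2026). We give a randomized algorithm that explicitly maintains *the set of vertices covered by a maximal matching* in $\operatorname{polylog} n$ amortized update time against an adaptive adversary. The edges of such a matching can be listed at any moment, in time nearly linear in their number. In particular, we maintain a 2-approximate vertex cover, with no $\epsilon$ in the ratio, in polylogarithmic time against an adaptive adversary. The algorithm does not keep the matched edges between listings, and doing so in polylogarithmic time remains open.

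## 1 Introduction

In the fully dynamic maximal matching problem, an $n$-vertex graph $G$ receives edge insertions and deletions, and a matching of $G$ must be kept maximal throughout. Against an *oblivious* adversary, Baswana, Gupta and Sen [BGS18] achieved logarithmic amortized update time, and Solomon [Sol16] achieved constant time. Both algorithms match a vertex to a random neighbor and rely on the adversary not knowing which one.

An *adaptive* adversary chooses each update after seeing the output, and progress in this model has been much slower. For a long time the best bound was $O(\sqrt m)$ [NS15], which is linear in $n$ for dense graphs. Bernstein, Bhattacharya, Kiss and Saranurak [BBKS25] obtained the first sublinear bounds: $\tilde O(n^{3/4})$ with randomization and $\tilde O(n^{8/9})$ without. Chuzhoy, Khanna and Song [CKS26] then gave a deterministic algorithm with $n^{1/2+o(1)}$ amortized update time. For maximal independent set, a polynomial gap between the two adversaries is unavoidable under standard hypotheses [BBFKS25]. The main question is whether the same is true for maximal matching.

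Two standard uses of a maximal matching depend only on *which vertices* it covers. These vertices form a vertex cover of at most twice the optimal size, and their number estimates the maximum matching size. Polylogarithmic bounds against an adaptive adversary are known for $(2+\epsilon)$-approximate vertex cover [BHI18, BCH17] and for better-than-2 estimates of the matching size [Beh23, BKSW24]. None of these algorithms certifies maximality. Nor does it help to run an oblivious algorithm and publish only its vertex set, since a free vertex that becomes matched reveals the random choice. As far as we know, the best published bound for maintaining the vertex set is the one of [CKS26].

**Our Results.** We maintain the vertex set in polylogarithmic time, and we can recover the edges on demand in time nearly linear in their number. So an adaptive adversary cannot force a polynomial cost for deciding which vertices to match. We do not solve the full problem: the edges are not kept between listings, and our algorithm is randomized.

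### 1.1 Our Results and Techniques

**Theorem 1.1.** *There is a randomized algorithm that, given an $n$-vertex graph $G$ that initially has no edges and undergoes $t\le n^{O(1)}$ edge insertions and deletions, explicitly maintains a set $C\subseteq V(G)$. With high probability:*

1. *after every update, $C$ is the set of vertices covered by some maximal matching of $G$;*
2. *the total running time is $(n+t)\operatorname{polylog}n$;*
3. *at any time, a maximal matching with vertex set $C$ can be listed in time $(|C|+1)\operatorname{polylog}n$.*

*This holds even if the adversary sees all past random choices of the algorithm.*

The maximal matching itself can therefore be reported once every $|C|$ updates at polylogarithmic amortized cost. For longer sequences, the algorithm can be restarted every $n^2$ updates. We have not tried to optimize the exponent of the logarithm.

As in [CKS26], we reduce the maximum degree $\Delta$ in $O(\log n)$ levels. A level may spend $\tilde O(\Delta)$ time on a vertex, provided that this happens only once per $\Delta/\operatorname{polylog}n$ updates. Three ideas make this possible.

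**Frames.** Every dense graph contains a nearly regular bipartite expander, which we call a *frame*. A frame has a perfect matching even after the removal of any balanced set of vertices that is sparse in every neighborhood. So its vertices can be declared matched without choosing any edges.

Deletions destroy regularity, and simply removing the vertices that lost degree can start an unbounded cascade. Instead, such a vertex either increases the weights of its edges or drops out, at random. The probabilities are chosen so that the spectrum is preserved, and the spectral gap then limits the cascade.

**Requests and quotas.** Once no dense subgraph is left, a vertex of high degree has many neighbors of much lower degree. We promise to always match such a vertex, call it a *request*, and pass only some of its edges to the next level.

Its neighbors may later join frames. Taking a vertex from a frame unbalances that frame, and the adversary can force a request to move to another frame with every deletion. When many requests compete for the same frames, we put these requests in frames of their own. This fixes *how many* vertices they take from each frame, but not which ones.

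**Slots.** The remaining requests put only a polylogarithmic load on each frame. The frame lends a few random vertices, its *slots*, to the next level. Taking a slot there stands for exchanging it with a vertex inside the frame.

We use several known ideas. Letting hard-to-match vertices take easier ones, and the role of slack, come from [BBKS25, CKS26]. Random vertex sampling is a standard way to regularize a graph (see, e.g., [CJMM24]), and our reweighting resembles a Doob transform. We redraw random choices on a Bentley–Saxe schedule [BS80], in the spirit of proactive resampling [BSS22]. Lemma 5.3 is a local search of the kind used for dynamic orientations [SaW20].

## 2 Preliminaries

We write $\tilde O$ to hide polylogarithmic factors. "With high probability" (whp) means with probability $1-n^{-c}$ for an arbitrarily large constant $c$. We use polynomially many such events and assume that all of them hold. Lists are balanced search trees, and we ignore rounding.

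Let $\epsilon=\log^{-2}n$. We fix parameters
$$\log n\ \ll\ 1/\phi\ \ll\ 1/\rho\ \ll\ 1/\delta\ \ll\ T\ \ll\ K\ \ll\ \gamma ,$$
where each is a sufficiently large constant power of the preceding one. All of them are polylogarithmic. The notation $\operatorname{poly}(x)$ hides an absolute exponent, so for example $\operatorname{poly}(T)\le\sqrt K$. We denote by $\sigma_2(A)$ the second largest singular value of $A$. It does not increase when we pass to a submatrix.

**Theorem 2.1** (Matrix Freedman inequality [Tro11]). *Let $Y_1,Y_2,\dots$ be symmetric matrix martingale differences of dimension $n^{O(1)}$. Suppose that $\|Y_i\|\le b$ and $\|\sum_i\mathbb E[Y_i^2\mid\text{past}]\|\le s^2$. Then whp all partial sums have norm $O(s\sqrt{\log n}+b\log n)$.*

The theorem applies to rectangular matrices by dilation. Its scalar case gives what we call the *Chernoff bound*: if terms in $[0,b]$ have conditional expectations that sum to at most $\mu$, then whp their sum is at most $2\mu+O(b\log n)$.

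For a vertex set $W$, let $H\{W\}$ be $H[W]$ with self-loops added to preserve degrees.

**Theorem 2.2** (Expander decomposition [SW19]). *For some $\phi_0=\Theta(\log^{-3}n)$, the vertices of a multigraph $H$ with $m\le n^{O(1)}$ edges can be partitioned whp in time $\tilde O(m)$ so that $H\{W\}$ has conductance at least $\phi_0$ for every part $W$, and at most $m/2$ edges join different parts.*

**The rebuilding schedule.** Our algorithms keep *items* in buckets $0,1,2,\dots$, and also in a queue. Queuing an item removes it from its bucket. Each queued item starts a *tick*. At tick number $i$, let $2^b$ be the largest power of two dividing $i$. The new item and the contents of all buckets below $b$ move to bucket $b$, and all of them are *processed* together.

Each queuing of an item causes it to be processed $O(\log n)$ times. At any moment, every item in a bucket was last processed at one of $O(\log n)$ ticks, which we call *active*.

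## 3 Frames

**Definition 3.1** (Frame). A *frame* is a bipartite multigraph with positive edge weights. Its matrix $A$, where $A_{uv}$ is the total weight between left vertex $u$ and right vertex $v$, must satisfy:

- **(F1)** all row and column sums are $1\pm\delta$;
- **(F2)** $\sigma_2(A)\le1-\phi$;
- **(F3)** all entries are at most $\delta^3$.

A frame with $N$ vertices has $N\ge\delta^{-3}$, and its two sides differ in size by at most $\delta N$. The next three lemmas construct frames, maintain them, and match them.

**Lemma 3.2.** *Let $H$ be a bipartite multigraph with all degrees in $[\beta D,D]$ and at most $\beta^3\delta^4D$ edges between any two vertices. In time $\tilde O(|E(H)|)$ we can find, whp, vertex-disjoint frames in $H$ that contain a $\phi\beta^2$ fraction of each side. Every edge in them has weight at most $1/(\phi\beta^2D)$.*

**Lemma 3.3.** *Suppose that an adaptive adversary deletes edges and kills vertices of a frame with $N$ vertices and maximum degree $D$. Call the number of kills plus the total weight of the deleted edges the* damage, *and assume that it is at most $\delta N$. Let $S=8/\phi$.*

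*We can maintain a shrinking set of* live *vertices, none of them killed, with scales $s_v\in[1,2S]$. Give each undeleted edge $uv$ between live vertices a* current weight *equal to $s_us_v$ times its weight. Whp:*

1. *the matrix of current weights has row and column sums $1\pm5\rho$ and $\sigma_2\le1-\phi/2$;*
2. *the number of vertices that are not live is at most $\operatorname{poly}(1/\rho)$ times the damage.*

*The time is $\tilde O(1)$ per deleted edge and $\tilde O(D)$ per unit of damage.*

**Lemma 3.4.** *Let $B$ be a nonnegative $N\times N$ matrix with row and column sums $1\pm O(\rho)$ and $\sigma_2(B)\le1-\phi/3$. Then its support has a perfect matching, which can be found in time nearly linear in the size of the support.*

### 3.1 Proof of Lemma 3.2

Apply Theorem 2.2, and consider a part with at least two vertices. Give its edges weight $1/D$, let $A$ be its matrix, and let $p_v$ be the weighted degree of $v$ inside it. The cut around a single vertex shows that $p_v\ge\theta:=\phi_0\beta$. The entries of $A$ are at most $\omega:=\beta^3\delta^4$, and $\omega/\theta^3\le\delta^3$.

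Keep each vertex $v$ independently with probability $p_v$, and divide the weight of each surviving edge $uv$ by $p_up_v$. Property (F3) and the bound on edge weights are immediate. The new degree of a kept vertex is a sum of independent terms of size at most $\delta^3$, with mean 1. This gives (F1).

For (F2), let $Z_{uv}=A_{uv}/\sqrt{p_up_v}$. Then $\|Z\|=1$, and Cheeger's inequality gives $\sigma_2(Z)\le1-\phi_0^2/2$. The new matrix arises from $Z$ in two steps. First we sample the rows and divide each kept row $u$ by $\sqrt{p_u}$. Then we do the same to the columns.

The rows of $Z$ have squared norm at most $\omega/\theta$. After the first step, the columns have squared norm at most $\omega/\theta^2$. So each step replaces a Gram matrix of norm $O(1)$ by an unbiased sum of independent rank-one terms of norm at most $\delta^3$. By Theorem 2.1, each step changes the squared singular values by at most $\delta$, and (F2) follows.

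Finally, the parts with at least two vertices contain half of the edges, and hence a $\beta/2$ fraction of each side. On each side of a part, the expected number of kept vertices is at least $\theta^2/\omega\ge\delta^{-3}$. So whp at least a $\theta/2$ fraction is kept. ∎

### 3.2 Proof of Lemma 3.3

We kill a vertex as soon as the total weight of its deleted edges exceeds $\rho/(4S^2)$. The number $k$ of all kills is then at most $\operatorname{poly}(1/\rho)$ times the damage. Deleted edges would contribute at most $\rho$ to any row sum, to any column sum, and to the norm. So we ignore deletions from now on. We write $A_{uv}=A_{vu}$.**The algorithm.** Initially $s_v=1$ for all $v$. Let $d_u=s_u\sum_{v\text{ live}}A_{uv}s_v$. While some live vertex $u$ has $d_u<1-4\rho$, we do the following.

- If $s_u\ge S$, we *freeze* $u$.
- Otherwise, $u$ makes a *step*. With probability $(1+\rho)^{-2}$ we multiply $s_u$ by $1+\rho$, and otherwise we *discard* $u$.

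Frozen and discarded vertices are not live. A vertex makes at most $\operatorname{poly}(1/\rho)$ steps, each costing $\tilde O(D)$.

**Concentration.** Let $w_v=0$ if $v$ is discarded, and $w_v=s_v^2$ otherwise. Each $w_v$ is a martingale. Let $W_L,W_R$ be the diagonal matrices of $w$ on the two sides, and let $Z$ be the set of vertices that have made a step. Whp, at all times:

- **(a)** $\sum_vA_{uv}w_v=1\pm2\delta$ for all $u$;
- **(b)** $\sum_{v\text{ live}}A_{uv}s_v$ increases by at most $\delta$ over any time interval, for all $u$;
- **(c)** $\|A^TW_LA-A^TA\|\le\delta$ and $\|AW_RA^T-AA^T\|\le\delta$;
- **(d)** $|Z|\le2\sum_{v\in Z}w_v+\operatorname{poly}(1/\rho)$.

The quantities in (a) and (c) are martingales, and the one in (b) is a martingale plus a nonincreasing process. By (F3), their increments and total variances are at most $\operatorname{poly}(1/\rho)\delta^3$, so Theorem 2.1 applies. For (d), the sum $\sum_{v\in Z}(w_v-1)$ is a martingale with increments $O(S^2)$. It has made at most $\operatorname{poly}(1/\rho)|Z|$ steps, and we apply Azuma's inequality to each prefix.

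**Part 1.** Right after a successful step, $d_u\le1-3\rho$. By (b), every $u\in Z$ that is live or frozen has $d_u\le1-2\rho$ from then on. All other live vertices have $d_u\le1+2\delta$.

Let $M=W_L^{1/2}AW_R^{1/2}$. By (c), $M^TM$ is within $4S^2\delta$ of $W_R^{1/2}A^TAW_R^{1/2}$. The latter has the same nonzero eigenvalues as $AW_RA^T$, which is within $\delta$ of $AA^T$. Hence $\sigma_2(M)\le1-\phi+O(S^2\delta)$. The matrix of current weights is a submatrix of $M$, so Part 1 follows.

**Part 2.** View $M$ as a symmetric matrix on the vertices that are not discarded. Let $z=\sqrt w-\mathbf 1_{\text{live}}\ge0$. It is supported on $Z$ and the killed vertices. For $u\in Z$ that is live or frozen, (a) gives
$$(Mz)_u\ \ge\ (1-2\delta)s_u-d_u\ \ge\ s_u-1\ \ge\ (1-1/S)z_u .$$
The last inequality holds because $z_u=s_u-1$ for live $u$, and $z_u=s_u\ge S$ for frozen $u$. Killed vertices contribute at most $4S^2k$ to $\|z\|^2$. Therefore
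$$z^TMz\ \ge\ (1-1/S)\left(\|z\|^2-4S^2k\right).$$

For an upper bound, consider the graph with edge weights $A_{uv}w_uw_v$. By (a), its degrees are $(1\pm2\delta)w_u$. So its normalized adjacency matrix is within $O(\delta)$ of $M$, and the top eigenvector of that matrix is the square root of the degrees. By Cauchy–Schwarz,
$$z^TMz\ \le\ \left(1-\frac\phi2+\frac{2\,w(\operatorname{supp}z)}{w(V)}\right)\|z\|^2 .$$

As long as $|Z|+k\le\phi N/(100S^2)$, the factor is at most $1-\phi/4$. The two bounds then give $\|z\|^2\le32S^2k/\phi$. Every $v\in Z$ that is not discarded has $z_v\ge\rho s_v/2$. So (d) yields $|Z|\le\operatorname{poly}(1/\rho)k$, since no step occurs while $k=0$.

This holds after every single step or kill. As the damage is at most $\delta N$, the condition on $|Z|+k$ never fails. Part 2 and the time bound follow. ∎

### 3.3 Proof of Lemma 3.4

Take any matching that is not perfect, and extend it to a bijection between the sides. Reorder the columns of $B$ by this bijection, and scale to obtain a matrix $Q$ with row and column sums in $[1-O(\rho),1]$. Adding a nonnegative matrix of norm $O(\rho)$ makes $Q$ doubly stochastic, with $\sigma_2\le1-\phi/4$.

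So for some $h=O(\log n/\phi)$, all entries of $Q^h$ are at most $1.1/N$, while its row and column sums are at least $0.9$. Every row and column of $Q^h$ thus has more than $N/2$ nonzero entries, and $Q^{2h}$ is positive.

This gives an alternating walk of length $O(h)$ from a free left vertex to a free right vertex. Its prefix up to the first free right vertex contains an augmenting path. Hence the Hopcroft–Karp algorithm [HK73] reaches a perfect matching in $O(h)$ phases. ∎

## 4 Main Algorithm: Proof of Theorem 1.1

The recursion needs a more general problem.

**Definition 4.1** (Instance). An *instance* with parameters $(\Delta,\ell)$ consists of a vertex set, a simple graph of *hard edges*, and a multiset of *arcs* $r\to w$ with $r\ne w$. We call $w$ the *target* of the arc. Sources of arcs are *requests*, and the other vertices are *ordinary*. With $\lambda=\Delta/K^3$, we require:

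- **(I1)** ordinary vertices have at most $\Delta$ hard edges, and requests have none;
- **(I2)** every request is the source of between $(1-\epsilon)\lambda$ and $\lambda$ arcs;
- **(I3)** every vertex is the target of at most $\ell\lambda$ arcs.

A *solution* is a matching of hard edges and arcs that covers every request and at least one endpoint of every hard edge.

An instance changes in *rounds*, and (I1)–(I3) hold after each round. A round consists of edge updates and touches.

- An *edge update* inserts a hard edge, or deletes a hard edge or an arc.
- A *touch* of $v$ may insert or delete $v$, change its hard edges, change the arcs leaving it, and delete arcs entering it.

Only a touched vertex can start or stop being a request.

**Theorem 4.2.** *Let $\mathcal I$ be a dynamic instance, initially without edges or arcs, with $\Delta\ge\gamma^{10}$ and $1/K\le\ell\le2/K$. Suppose that it undergoes $F$ edge updates, and let $X$ be the number of touches plus $\gamma^3F/\Delta$.*

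*The algorithm of Section 5 maintains an instance $\mathcal I'$ on a subset of the vertices, with parameters $(K^4\Delta/\gamma,\ (1+O(\epsilon))\ell)$. Whp, apart from initialization, it takes time $\operatorname{poly}(\gamma)\Delta X$ and makes at most $K^4X$ touches in $\mathcal I'$.*

*An update of a hard edge causes at most one update of a hard edge in $\mathcal I'$, or else at most two arc deletions. An arc deletion causes at most one arc deletion.*

Let $\mathcal I_0$ be $G$, with $\Delta_0=n$, $\ell_0=1/K$ and no requests. Its solutions are the maximal matchings of $G$. Obtain $\mathcal I_{j+1}$ from $\mathcal I_j$ by Theorem 4.2, until the first level $J$ with $\Delta_J<\gamma^{10}$. Then $J\le\log n$, and so $\ell_j\le2/K$ for all $j$.

**Theorem 4.3.** *We can maintain a set $U$ of vertices of $\mathcal I_J$ with the following property. Whp, after every round, a solution of $\mathcal I_0$ that leaves exactly $U$ unmatched can be listed in time $\tilde O(n-|U|+1)$.*

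*The time is $\operatorname{poly}(\gamma)$ per touch or edge update of $\mathcal I_J$, plus $\operatorname{poly}(\gamma)$ times the running time of the levels.*

**Completing the proof.** We output $C=V(G)\setminus U$. Every level receives at most $2t$ edge updates. So the values $X_j$ of Theorem 4.2 satisfy $\Delta_0X_0=\gamma^3t$ and
$$\Delta_{j+1}X_{j+1}\ \le\ \frac{K^8}{\gamma}\,\Delta_jX_j+2\gamma^3t .$$
Hence $\Delta_jX_j\le4\gamma^3t$ for all $j$. The total time is $\operatorname{poly}(\gamma)\,t$, plus $\tilde O(n)$ for initialization. Theorem 1.1 follows. ∎

## 5 Reducing the Degree: Proof of Theorem 4.2

Let $\alpha=\Delta/\gamma$. The output instance has $\Delta'=K^4\alpha$ and $\lambda'=K\alpha$.

When a vertex has received $\alpha$ hard-edge insertions since its last touch, we treat it as touched. This adds at most $X$ touches.

### 5.1 Data Structures and Invariants

**Owning vertices.** We run Lemma 3.3 on every frame that we create. At creation, each vertex of the frame joins the frame's *pool* independently with probability $\rho^2$.

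The frame *owns* some of its live vertices. Initially it owns all of them, except for pool vertices left out to make the two sides equal. A vertex stops being owned in one of three ways:

- it stops being live;
- it is *released*, which happens only to pool vertices;
- the frame is *dissolved*, which happens as soon as its damage plus its number of releases would exceed $\delta N$.

No vertex is owned by two frames. A live vertex that is not owned remains in the frame as a placeholder, together with its edges. Only edges between two owned vertices are ever reported to Lemma 3.3 as deleted.

**Observation 5.1.** *Every live vertex has current weight at most $\rho$ to the pool, and each side has at least $\rho^2N/8$ owned pool vertices.*

**Proof.** By the Chernoff bound, the original weight to the pool is at most $3\rho^2$, and each side starts with at least $\rho^2N/4$ pool vertices. Weights grow by a factor of at most $4S^2$. At most $\operatorname{poly}(1/\rho)\delta N$ vertices stop being owned. ∎

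There are two kinds of frames.

**Hubs.** A *hub* is a frame made of hard edges. Its edges will have weight at most $\gamma^3/\Delta$, so it has at least $\gamma^7$ vertices. Its two sides are called *nodes*, and $\bar\nu$ denotes the node opposite to $\nu$.

Each node has $\kappa=KT^4$ *positions*. Each position is filled by an owned pool vertex on that side, called its *slot*. The other owned vertices are *members*, and only members are released. An ordinary vertex that no hub owns is *plain*.

**Request frames.** The left vertices of a *request frame* are requests. Its right vertices are artificial *dummies*, each belonging to a node. Each of its edges stands for an arc of the request at that edge.

An owned request is *covered*, and any other request is *open*. We keep a bijection $\pi$ between the covered requests and the owned dummies of each request frame.

The *quota* $q(\nu)$ is the number of owned dummies that belong to $\nu$. If $o(\nu)$ is the number of vertices that the hub owns on side $\nu$, we maintain
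$$o(\nu)-q(\nu)=o(\bar\nu)-q(\bar\nu). \tag{1}$$

**Locations.** Plain vertices, slots and open requests are *present*. They are the vertices of $\mathcal I'$. Every other vertex is *located* at a node:

- a member is located at its own side;
- a covered request $r$ is located at $\bar\nu$, where $\pi(r)$ belongs to $\nu$.

A vertex *moves* when it is touched, when its status changes (plain, member, slot, open or covered), or when its partner under $\pi$ changes.

An arc *dies* when it is deleted or its target moves. A dead arc is deleted from its request frame and loses its approval (defined below). If it is still in $\mathcal I$, it can be used again when its source is next processed.

**Young slots.** When $v$ is touched, we let $Y(v)$ be the set of its hard edges or outgoing arcs that lead to current slots. An element leaves $Y(v)$ when it is deleted or its slot moves.

An ordinary vertex $v$ is *anchored* while $|Y(v)|\ge K^2\alpha$. It then puts *charge* $2^{-\lfloor\log|Y(v)|\rfloor}$ on the slot of each element of $Y(v)$. A request $v$ puts charge $1/\lambda$ on the slot of each element of $Y(v)$.

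### 5.2 Update Procedures

We use the rebuilding schedule. Its items are the plain vertices, the positions and the open requests. Queuing a slot means queuing its position. Processing will classify ordinary present vertices as *light* or *heavy*, and will *approve* open requests. Initially all vertices are plain and light, and they are in no bucket.

To handle a round, we apply the following rules until none applies, then run one tick, and repeat until the queue is empty.

**(R1)** Kill every touched vertex in the frame that owns it, report deleted and dead edges, and run Lemma 3.3. Release pool vertices to restore (1) and to keep each request frame balanced. Pair up vertices that lost their partners under $\pi$. Dissolve frames as required. Queue every vertex that is touched or stops being owned, and every position that loses its slot.

**(R2)** A slot whose total charge exceeds $\epsilon\ell$ becomes a member, and its position is queued.

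**(R3)** Queue a present vertex in each of the following cases:

- it is light, and since its classification its neighbors have been classified light $K^3\alpha$ times;
- it is heavy, and half of its offers (defined below) have died;
- it stops being anchored;
- it is an approved request, and $\epsilon\lambda$ of its approved arcs have died.

A tick processes its items in four steps.

**Step 1: Drawing slots.** The slots of the processed positions become members. Each of these positions is then refilled with a uniformly random pool member of its node. Let $Z$ consist of the new slots and the processed plain vertices.

**Step 2: Creating hubs.** Let $H$ consist of the hard edges between plain vertices that have an endpoint in $Z$. While $H$ has a subgraph of minimum degree greater than $\alpha$, do the following.

- Take the maximal such subgraph and keep only the edges that cross a random bipartition. Whp all degrees remain at least $\alpha/3$.
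- Apply Lemma 3.2 with $D=\Delta$ and $\beta=1/(3\gamma)$. The resulting frames are new hubs.
- Remove their owned vertices from $H$, and queue their positions.

The loop ends after $\operatorname{poly}(\gamma)$ iterations. We then orient $H$ with out-degrees at most $\alpha$.

**Step 3: Classifying.** Consider each $v\in Z$ that is present and not anchored. If $v$ is plain, let $N^-(v)$ be its in-neighbors in $H$. If $v$ is a slot, let $N^-(v)$ be all its present neighbors.

If $|N^-(v)|\ge K^2\alpha$, then $v$ is *heavy*, and it *offers* arcs to $K^2\alpha$ vertices of $N^-(v)$. An offer dies when its edge is deleted or its target moves. Otherwise $v$ is *light*.

**Step 4: Approving or covering requests.** Let $W$ be the set of processed requests. A node is *crowded* if more than $T\lambda$ arcs leaving $W$ have targets located at it. We alternate between the following two operations until $W$ is empty.

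*(a) Approving.* While some $r\in W$ has at most $\epsilon\lambda$ arcs to crowded nodes, *approve* $r$ and remove it from $W$. Its *approved arcs* are those whose targets are plain, open, or located at uncrowded nodes, together with those in $Y(r)$.

*(b) Covering.* Give each crowded node that receives $d$ arcs from $W$ a set of $\lfloor d/\lambda\rfloor$ new dummies. Sort these arcs by source and deal them cyclically to the dummies.

This defines a multigraph between $W$ and the dummies. Its degrees are in $[\epsilon\lambda,2\lambda]$, and its multiplicities are at most $\lceil\lambda/T\rceil$. Lemma 3.2 yields new request frames with edge weights at most $1/(\phi^2\lambda)$. Their covered requests leave $W$, and we recompute which nodes are crowded.

Each execution of (b) covers a $\phi\epsilon^2/8$ fraction of $W$, so there are fewer than $T$ iterations.

We record two consequences of these rules.

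- Every undeleted edge between owned vertices of a request frame has its target located at the node of its dummy. That target is a member or is covered by an *older* frame.
- When no rule applies, no owned dummy belongs to a dissolved hub. Otherwise, such a dummy in the oldest possible frame would have edges only to the pool. This contradicts Lemma 3.3 and Observation 5.1.

**Lemma 5.2.** *When the queue is empty, the following hold.*

1. *A light vertex has at most $\Delta'$ light neighbors.*
2. *A vertex is the target of $O(\alpha\log n)$ offers of heavy vertices.*
3. *Every open request has at least $(1-4\epsilon)\lambda$ approved arcs.*
4. *At most $T^3\lambda$ approved arcs have targets located at any one node.*

*Parts 2 and 4 hold at all times. Moreover, a vertex has at most $3K^2\alpha$ present neighbors when it is classified light.*

**Proof.** In one tick, at most $\kappa$ slots are drawn from a node, each uniformly among at least $\gamma^6$ vertices. By the Chernoff bound and (I3), the slots drawn in that tick include:

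- at most $\alpha/\log^2n$ of the neighbors that any given vertex has at that moment;
- the targets of $O(\ell\lambda\log n)$ arcs of any given request.

All current slots were drawn at active ticks.

Suppose that a plain vertex $v$ is classified light. It has at most $(K^2+1)\alpha$ plain neighbors. Each of its edges to a slot is of one of three kinds:

- it existed when the slot was drawn;
- it lies in $Y(v)$;
- it was inserted by an edge update after the last touch of $v$.

There are at most $\alpha$, $K^2\alpha$ and $\alpha$ edges of these kinds. A light slot has fewer than $K^2\alpha$ present neighbors by definition. This proves the last assertion, and (R3) then gives Part 1.

In each active tick, a vertex receives at most $\alpha$ offers from plain vertices and at most $\alpha$ offers from slots. This gives Part 2.

When a request is approved, it loses at most $\epsilon\lambda$ arcs to crowded nodes. It also loses its arcs to slots drawn after its last touch, and there are $O(\ell\lambda\log^2n)\le\epsilon\lambda$ of these. Together with (I2) and (R3), this gives Part 3.

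During one execution of (a), an uncrowded node stays uncrowded, so it receives at most $T\lambda$ approved arcs. There are at most $T$ executions in each of $O(\log n)$ active ticks. This gives Part 4. ∎

### 5.3 The Output Instance

The hard edges of $\mathcal I'$ are the hard edges between light vertices. Its requests are the open requests, the heavy vertices and the present anchored vertices. Their arcs will be selected from the following *offers*.

- A heavy vertex makes the offers of Step 3.
- A present anchored vertex $v$ offers the edges of $Y(v)$.
- For an approved arc $r\to w$, the request $r$ offers an arc to $w$ if $w$ is present. If $w$ is located at a node, it offers an arc to the slot of the position *assigned* to $w$.

**Assigning positions.** Each located target of approved arcs is assigned one position of its node. A new target gets an arbitrary position. We add approved arcs one at a time.

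A position *overflows* when its targets have more than $(1+\epsilon)\ell\lambda$ approved arcs. By (I3), these targets can then be split into three groups with at most $\ell\lambda$ arcs each. We move the groups to the three least loaded positions of the node. By Lemma 5.2(4) and the choice of $\kappa$, each of these had at most $\epsilon\ell\lambda/4$ arcs.

Consider the total excess of the positions over $(1+\epsilon/2)\ell\lambda$. Each added arc raises it by at most 1, and each overflow lowers it by at least $\epsilon\ell\lambda/2$. So there are $O(K/\epsilon)$ overflows per approved request, amortized.

**The load of the offers.** Let $D_r$ be the number of offers of $r$. When the queue is empty, $D_r\ge\lambda'/\epsilon$, and for every $w$,
$$\sum_{\text{offers }r\to w}1/D_r\ \le\ \ell^*:=(1+O(\epsilon))\ell. \tag{2}$$
Indeed, heavy vertices contribute $O(\log n/K^2)\le\epsilon\ell$. If $w$ is not a slot, approved arcs contribute at most $\ell/(1-4\epsilon)$. If $w$ is a slot, the targets assigned to its position contribute at most $(1+\epsilon)\ell/(1-4\epsilon)$. The elements of the sets $Y(v)$ contribute $O(\epsilon\ell)$, by (R2).

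We must keep only $\lambda'$ offers per request, and we can afford to lose only a factor $1+O(\epsilon)$ in the load.

**Lemma 5.3.** *Suppose that the offers change in rounds, that they satisfy (2) and $D_r\ge\lambda'/\epsilon$ after each round, and that each vertex is incident to $O(\Delta)$ of them. Suppose that every new request is* marked, *and that every deleted offer is incident to a marked vertex, except for $O(F)$ single deletions. Let $\tau$ be the total number of marks.*

*Then we can maintain a subset of the offers that satisfies (I2) and (I3) with parameters $\lambda'$ and $(1+O(\epsilon))\ell^*$. It changes only through the single deletions and through $\tau\operatorname{poly}(T)K+F\operatorname{poly}(T)K/\lambda'$ touches. The time is $\operatorname{poly}(\gamma)(\Delta\tau+F)$, plus $\tilde O(1)$ per changed offer.*

**Proof.** Each request *selects* $\lambda'$ of its offers. Let $y(w)$ be the number of selected offers with target $w$, and let $\theta=\epsilon^2\ell^*\lambda'/\log n$. We store an estimate of $y(w)$, and refresh it whenever it is off by $\theta$.

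Suppose that a request has a selected offer to $w$ and an unselected offer to $w'$, and that the estimate for $w$ exceeds the estimate for $w'$ by $4\theta$. Then the request swaps the two offers. A swap lowers $\sum_wy(w)^2$ by $\Omega(\theta)$. Each request finds its swaps using heaps.

Suppose that no swap applies. Let $y^*$ be the largest value of $y$, and let $V_i=\{w:y(w)\ge y^*-6\theta i\}$. For some $i=O(\log n/\epsilon)$, we have $|V_{i+1}|\le(1+\epsilon)|V_i|$.

A request with a selected offer into $V_i$ has all its unselected offers in $V_{i+1}$. These are at least a $1-\epsilon$ fraction of its offers. By (2), there are at most $\ell^*|V_{i+1}|/(1-\epsilon)$ such requests. Therefore
$$(y^*-6\theta i)\,|V_i|\ \le\ \lambda'\ell^*|V_{i+1}|/(1-\epsilon),$$
and so $y^*\le(1+O(\epsilon))\ell^*\lambda'$. This argument allows requests to have fewer than $\lambda'$ selected offers.

In each round, we first update the offers and perform swaps until none applies. We then add the missing selections one at a time, performing swaps after each. An addition raises $\sum_w y(w)^2$ by $O(\ell^*\lambda')$, so it pays for $O(\log n/\epsilon^2)$ swaps. There are $O(\lambda'\tau+F)$ additions. A refresh costs $\tilde O(\Delta)$ and occurs once per $\theta$ changes of $y(w)$. This gives the time bound.

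The output is a lazily updated copy of the selection. Deleted offers leave it at once, and marked vertices are touched. At the end of a round we make two further kinds of touches.

- A request that is marked, or that has more than $\epsilon\lambda'$ selected offers outside the output, replaces its output arcs by its selection.
- A vertex that is the target of more than $\epsilon\ell^*\lambda'$ unselected output arcs drops these arcs.

This ensures (I2) and (I3). Each touch of an unmarked vertex is paid for by at least $\epsilon\ell^*\lambda'$ changes of the selection. ∎

When the queue becomes empty, we pass the net changes of the offers to Lemma 5.3. We mark every vertex that moved or was processed. We also mark every slot whose position overflowed or had an assigned target that moved. By Lemma 5.2(1), $\mathcal I'$ is an instance with the stated parameters.

Every hard edge or arc of $\mathcal I'$ has a *parent* in $\mathcal I$, namely the hard edge or arc it came from. A hard edge of $\mathcal I$ is the parent of at most one hard edge, or else of at most two arcs. An arc is the parent of at most one arc. This gives the claim of Theorem 4.2 about edge updates.

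### 5.4 Bounding the Running Time

Write $\Pi$ for a factor $\operatorname{poly}(T)$. Consider any prefix of the execution, possibly ending in the middle of a round. We count:

- $a$, the number of times a vertex is touched or stops being owned, and is then plain;
- $u$, the number of times a vertex is touched or stops being owned, and is then open;
- $m$, the number of moves;
- $q$, the number of queuings, of which $q_s$ are for positions;
- $g$, the number of queuings of ordinary vertices by (R3).

Hubs are created from vertices that have been touched or owned before, or that have received an edge update. Each vertex of the last kind that was never touched has degree below $\alpha$, so it cannot join a hub. Hence at most $a$ vertices ever join hubs, counted with repetition. Likewise, at most $u$ requests are ever covered.

*Request frames.* Touches and edge updates cause damage $O(X)$. A move kills at most $\ell\lambda$ arcs, so it causes damage at most $\Pi/K$. By Lemma 3.3 and the rule for dissolving,
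$$u\le\Pi(X+m/K).$$

*Hubs.* Their total damage is $O(X)$, and quotas change at most $2u$ times. Each release compensates for a change of quota or for a vertex that stopped being live. Hence
$$a\le\Pi(X+u).$$

*Positions.* A new hub owns at least $\gamma^6$ vertices and queues $2\kappa$ positions. At most $\Pi X$ slots stop being live. Each touch creates total charge $O(\log n)$ over time, and each use of (R2) removes charge at least $\epsilon\ell$. Hence
$$q_s\le a/K+\Pi KX+g.$$

*Moves.* Each change of ownership causes $O(1)$ moves, and so does each processing of a position. Hence
$$m=O(X+a+u+q_s\log n).$$

*Rule (R3).* There are $O(q\log n)$ classifications, and each light one affects at most $3K^2\alpha$ neighbors. A move kills $O(\alpha\log n)$ offers of heavy vertices and at most $\ell\lambda$ approved arcs. A vertex stops being anchored at most once per touch. Hence
$$g\le O(X)+\Pi(q+m)/K,\qquad q\le a+u+q_s+g+\Pi(X+m/K).$$

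Combining these inequalities gives $m+q\le\Pi KX+\Pi(m+q)/K$. Since $\Pi\le\sqrt K$, we conclude that
$$m+q\le\Pi KX.$$
In particular, every round terminates, and the number of ticks is polynomial in $n$.

Each move, each processing of an item, each overflow and each unit of damage costs $\operatorname{poly}(\gamma)\Delta$ time. Including the overflows, there are $\tau\le\Pi K^2X$ marks. Also $F/\lambda'\le X$. So Lemma 5.3 makes at most $\Pi K^3X\le K^4X$ touches. This completes the proof of Theorem 4.2. ∎

## 6 From the Levels to a Maximal Matching: Proof of Theorem 4.3

Following parents, every arc of $\mathcal I_{j'}$ has an ancestor in $\mathcal I_j$ for each $j\le j'$. We say that the arc *passes through* a vertex $w$ of level $j$ if this ancestor is an arc with target $w$.

The offers that come from arcs with target $w$ all have the same target. By induction, all arcs of level $j'$ that pass through $w$ have the same target. So (I3) gives:

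**Observation 6.1.** *At most $2\lambda_{j'}/K$ arcs of level $j'$ pass through any one vertex of level $j\le j'$.*

### 6.1 The Last Level

Every request $r$ of $\mathcal I_J$ holds a *chosen* arc $f(r)$. The chosen arcs have distinct targets and form no cycle. So they form disjoint paths, each consisting of requests followed by one ordinary vertex.

On each path we match the first arc, the third arc, and so on, which covers all requests. We store the paths in balanced trees, so we know which of their last vertices are matched.

On the remaining ordinary vertices we maintain a maximal matching of the hard edges, by scanning the neighbors of any vertex whose status changes. This gives a solution of $\mathcal I_J$. We let $U$ be its set of unmatched vertices.

The choices are made on a rebuilding schedule whose items are the requests. It runs after all levels have finished the round. We clear $f(r)$ and queue $r$ in the following cases.

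- **(E1)** The request $r$ is touched, or $f(r)$ is deleted.
- **(E2)** A request that has an arc to the target of $f(r)$ is touched.
- **(E3)** A request frame is created at some level, and $f(r)$ passes through the target of one of its arcs.

At most one chosen arc passes through any vertex, and we store it there. So the cost of these rules is as claimed in Theorem 4.3.

A tick clears the choices of its requests and then handles the requests one at a time. Request $r$ chooses uniformly among its *allowed* arcs. These are the arcs whose target is neither the target of a chosen arc nor the first vertex of the path of $r$.

**Lemma 6.2.** *At least half of the arcs of $r$ are allowed whenever $r$ chooses. Moreover, fix a tick and, before it starts, a function $h$ on the vertices of one level with $0\le h\le b$ and $\sum_wh(w)\le2$. Whp, the vertices passed through by the arcs chosen in that tick have total $h$-value $O(1/K+b\log n)$.*

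**Proof.** As long as the first claim holds, each arc is chosen with conditional probability at most $3/\lambda_J$. The second claim then follows from Observation 6.1 and the Chernoff bound.

For the first claim, let $h(w)$ be the number of arcs from $r$ to $w$, divided by $\lambda_J$. Then $h\le2/K$. By (E2), choices made before the last touch of $r$ block none of its arcs. The later active ticks, including the current one, block an $O(\log^2n/K)$ fraction. The first vertex of the path of $r$ blocks an $O(1/K)$ fraction. The lemma follows by induction on time. ∎

### 6.2 Listing the Matching

**Sampling the frames.** In every frame of every level, we keep each edge independently with probability equal to its current weight divided by $\delta$. A kept edge gets weight $\delta$.

By Theorem 2.1 and Lemma 3.3, each sampled frame has row and column sums $1\pm O(\rho)$ and $\sigma_2\le1-\phi/2+\rho$. If the edges of each vertex are grouped by weight when the frame is created, sampling takes $\tilde O(1)$ time per vertex.

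Call an arc a *candidate* if it is chosen, or if it is a sampled edge between owned vertices of a request frame. In each level, let $\Gamma$ consist of the located vertices that candidates pass through, together with their partners under $\pi$. A candidate of a request frame is *in conflict* if another candidate passes through its target.

**Lemma 6.3.** *Whp, every live vertex $v$ of every frame has sampled weight $O(\rho)$ on its edges to the pool, its edges to $\Gamma$, and its edges in conflict.*

**Proof.** We treat the chosen arcs and the sampled candidates separately.

*Chosen arcs.* A chosen arc is deleted when a located vertex that it passes through moves. So the frame and the partner of that vertex are the same as when the arc was chosen.

Apply Lemma 6.2 to each active tick, with $h(w)=A_{vw}$ and with $h(w)=A_{v\pi(w)}$. Here $b\le\delta^3$. The part of $\Gamma$ that is due to chosen arcs thus has current weight at most $\rho$ from $v$.

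Next, let $h(w)$ be the weight of the edges of $v$ whose arcs have target $w$. Then $h\le\operatorname{poly}(T)/K$. By (E3), only ticks after the creation of the frame matter. So the edges of $v$ whose targets are passed through by chosen arcs also have current weight at most $\rho$.

*Sampled candidates.* By Observation 6.1, a sampled candidate passes through a given vertex with probability at most $\operatorname{poly}(T)/K$. These events are independent for different vertices of one level. For the vertices of the frame of $v$, they do not involve that frame's own edges, because the targets of those edges lie outside it. By the Chernoff bound, this part of $\Gamma$ has current weight at most $\rho$ from $v$.

The three sets bounded so far, and the pool, are independent of the sample at $v$. So their sampled weight is $O(\rho)$.

It remains to bound conflicts between sampled candidates. For a target $w$, consider the event that a sampled edge of $v$ has target $w$ and that another sampled candidate passes through $w$. These events are independent for different $w$, and their probabilities sum to at most $\operatorname{poly}(T)/K$. So whp $O(\log n)$ of them occur. Each involves $O(\log n)$ edges of $v$, and their total sampled weight is $O(\delta\log^2n)\le\rho$. ∎

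**Lifting a solution.** We start from the solution of $\mathcal I_J$ and work upward. Suppose that we have a solution $M'$ of $\mathcal I_{j+1}$ in which every arc is a candidate or an ancestor of one. We build such a solution $M$ of $\mathcal I_j$, with the same unmatched vertices, in three stages.

*Stage 1.* Replace each edge of $M'$ by its parent. An endpoint changes only when a slot is replaced by a target assigned to its position. In that case we say that the slot is *recalled*. Each target is assigned to one position, so the result is a matching.

*Stage 2.* Go through the request frames from the youngest to the oldest. In each, take the owned vertices, and remove the pair $r,\pi(r)$ for every request $r$ that is already matched. Find a perfect matching of the remaining vertices, using sampled edges that are not in conflict. Add the corresponding arcs to $M$.

This is possible because the remaining set is balanced and omits only vertices of the pool and of $\Gamma$. By Lemma 6.3, its sampled matrix satisfies the hypothesis of Lemma 3.4. The targets of the added arcs are distinct and previously unmatched, since the arcs are not in conflict and their targets are members or lie in older frames.

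*Stage 3.* In each hub, take the unmatched members and the recalled slots. Add a perfect matching of them to $M$.

Again only vertices of the pool and of $\Gamma$ are omitted. So Lemmas 6.3 and 3.4 apply, once we show that this set is balanced. For a node $\nu$, let:

- $x_\nu$ be the number of its members matched in Stages 1 and 2;
- $c_\nu$ be the number of its recalled slots;
- $d_\nu$ be the number of its dummies removed in Stage 2.

Count the arcs of $M$ whose targets are located at $\nu$. Each of them accounts for a recalled slot of $\nu$ or for a dummy of $\nu$ that was not removed. Each has as its target either a member of $\nu$, or a covered request whose partner was removed and belongs to $\bar\nu$. Thus
$$q(\nu)-d_\nu+c_\nu\ =\ x_\nu+d_{\bar\nu}.$$

The number of vertices that we must match on side $\nu$ is therefore
$$o(\nu)-\kappa-x_\nu+c_\nu\ =\ o(\nu)-q(\nu)-\kappa+d_\nu+d_{\bar\nu}.$$
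By (1), this number is the same on both sides.

**Correctness.** The matching $M$ covers all members and all covered requests. It covers a present vertex exactly when $M'$ does. So $M$ and $M'$ leave the same vertices unmatched.

Open requests, heavy vertices and present anchored vertices are requests of $\mathcal I_{j+1}$, so they are matched. A hard edge with two unmatched endpoints would thus join two light vertices. It would then be a hard edge of $\mathcal I_{j+1}$ that $M'$ fails to cover. Hence $M$ is a solution of $\mathcal I_j$.

At level 0 we obtain a maximal matching of $G$ that leaves exactly $U$ unmatched. Within one level, the total size of the frames is proportional to the number of members and covered requests, and all of these are matched. So listing takes time $\tilde O(n-|U|+1)$. It succeeds whp, and in particular the matching exists. This completes the proof of Theorem 4.3. ∎
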